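\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\Qed{\hfill$\Box$\par\medskip}
\def\b{\overline}
\def\m{\mathbb}
\def\mc{\mathcal}
\def\eps{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Involutions on surfaces with $K^2<\frac{24}{5}\chi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a minimal surface of general type whose canonical model contains no curve of canonical degree $\leq 3$. We prove that if $K_S^2\leq(24/5-\eps)\chi(\mc O_S)$ and $\chi(\mc O_S)$ is large, then $S$ has an involution or a fibration of bounded genus. The constant $24/5$ is optimal. No assumption is made on the irregularity or on the canonical map. As an application, if $K_S^2<4\chi(\mc O_S)-16$ and $\chi(\mc O_S)$ is large, then $S$ is hyperelliptic or has a fibration whose genus is bounded by an absolute constant.
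\end{abstract}

\section{Introduction}

We start from the question of why a surface of general type should have a small ratio $K^2/\chi$. Two reasons are classical: the surface may be fibred in curves of small genus, or it may be a double cover with a large branch curve. By Castelnuovo's inequality, a surface with $K^2<3p_g-7$ is a double cover of a ruled surface. Reid \cite{Re} conjectured that the surfaces with $K^2\leq(4-\eps)\chi$ and $\chi$ large have a pencil of bounded genus. For hyperelliptic surfaces this was proved by Xiao \cite{Xi}, and Rito and Mart\'i S\'anchez \cite{RM} bounded the minimal genus of a rational hyperelliptic pencil in the whole region $K^2<4\chi-6$. In both papers the involution is part of the hypothesis.

Here we go in the opposite direction, and beyond the line $K^2=4\chi$: we deduce the existence of the involution from the invariants. For surfaces whose canonical model has no curve of degree $\leq3$, we show that the two classical reasons are asymptotically the only ones up to the ratio $24/5$, where triple planes appear (Theorem \ref{thm1}). On and below the line $K^2=4\chi$ we also describe the quotient (Theorem \ref{thm3}).

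The earlier results of this kind that we know require a map to be given in advance. For surfaces of maximal Albanese dimension one has $K^2\geq4\chi$ (Pardini \cite{Pa}), and equality characterizes double covers of abelian surfaces \cite{BPS,LZ}. For these surfaces Lu and Zuo \cite{LZ} showed that $K^2<\frac92\chi$ forces an involution, and Du and Ling \cite{DL} proved that $K^2\geq6\chi$ if the Albanese map is birational. The proofs use \'etale covers, so they do not apply to simply connected surfaces. The number $24/5$ is the limit of Stankova-Frenkel's bound $24(g-1)/(5g+1)$ for the slope of trigonal fibrations \cite{St}.

We work on the blow-up $X$ of the diagonal in the square of the canonical model. Its exceptional divisor $E$ satisfies $E^4=c_2-K^2$. This identity underlies the double point formula, and Du and Ling apply it to the fibre square of a finite map. Having no such map, we use it through Riemann--Roch. If $c_2-K^2$ is large, certain line bundles on $X$ have a large $H^2$, and this produces a surface in $X$ which meets $E$ in a large curve. We then show that this surface is the graph of an involution.

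Section \ref{MR} states the results. In Section \ref{Diag} we study the positivity of line bundles on $X$. Section \ref{Corr} determines the surfaces of $X$ having a large intersection with $E$. Section \ref{BE} gives the cohomological estimate for $c_2$, and Section \ref{PT} concludes the proofs.

\bigskip
\noindent{\bf Notation}

The ground field is $\m C$. Throughout, $S$ is a smooth minimal projective surface of general type, $\Sigma$ is its canonical model and $K$ is the canonical class of either. We write $\chi=\chi(\mc O_S)$ and $c_2=12\chi-K^2$. The {\em degree} of a curve $C\subset\Sigma$ is $KC$, and $k(S)$ is the least degree of a curve on $\Sigma$. Thus the $(-2)$-curves of $S$ do not affect $k(S)$. For an involution $i$ of $S$, the divisorial part of the fixed locus is $R_i$. A {\em fibration} is a morphism onto a curve with connected fibres, and its {\em genus} is that of a general fibre. We call $S$ {\em hyperelliptic} if it is birational to a double cover of a ruled surface. Subvarieties are irreducible.

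\section{Main results}\label{MR}

\begin{theorem}\label{thm1}
For every $\eps>0$ there is a number $N$ with the following property. If $k(S)\geq4$, $\chi>N$ and
$$K^2\leq\left(\frac{24}{5}-\eps\right)\chi,$$
then $S$ has a fibration of genus $\leq N$ or an involution $i$ with $KR_i>K^2/2$.

For $k(S)=3$ the same holds with $9/2$ in place of $24/5$.
\end{theorem}

The condition $k(S)\geq4$ holds, for instance, if $K$ is divisible by an integer $\geq4$. It also holds if $S$ has Picard number one and $K^2>9$; in that case $S$ has no fibration.

Theorem \ref{thm1} comes from an inequality valid for every value of $k(S)$. Let $\sigma=\sigma(S)$ be the Seshadri constant of $K$ at a very general point $p$, i.e. the infimum of $KC/\mult_pC$ over the curves $C\ni p$. Put
$$\rho(S):=\max\left\{\frac12,\ \frac{2}{k(S)},\ \frac{KR_i}{K^2}\right\},$$
where $i$ runs over the involutions of $S$, if any.

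\begin{proposition}\label{thm2}
For every $\eps>0$ there is a number $N$ such that $\sigma(S)\geq N$ implies
$$c_2\leq\big(1+\rho(S)+\eps\big)K^2.$$
\end{proposition}

Near the line $K^2=4\chi$ we get more.

\begin{theorem}\label{thm3}
For every integer $c$ there is a number $N$ with the following property. If $k(S)\geq3$, $\chi>N$ and $K^2\leq4\chi+c$, then $S$ has a fibration of genus $\leq N$ or an involution whose quotient has Kodaira dimension $\leq0$. If $c<-16$, then in the second case the quotient is ruled, so $S$ is hyperelliptic.
\end{theorem}

In particular, the regular surfaces with $k(S)\geq3$, $K^2<4\chi-16$ and $\chi$ large either have a fibration of bounded genus or are among the surfaces studied in \cite{RM}.

\begin{remark}
The constant $24/5$ cannot be increased. Let $S$ be the cyclic triple plane branched over a general curve of degree $3m$, $m\geq4$, and let $H$ be the pull-back of a line. Then
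$$K=(2m-3)H,\qquad K^2=3(2m-3)^2,\qquad \chi=\tfrac12(5m^2-9m+6),$$
so $K^2/\chi$ tends to $24/5$ from below. Every curve has degree $\geq2m-3$, so there is no fibration of bounded genus. As $S$ is simply connected, its automorphisms preserve $|H|$. Hence they induce projective automorphisms of the branch curve, and ${\rm Aut}(S)=\m Z/3$.
\end{remark}

\begin{remark}
The number $k(S)$ enters the proof at one place only, case b) in the proof of Proposition \ref{surfaces}. We do not know whether Theorems \ref{thm1} and \ref{thm3} hold without the assumptions on it.
\end{remark}

\section{Blow-up of the diagonal}\label{Diag}

Recall that $\sigma^2\leq K^2$, and that a curve through a very general point has degree $\geq\sigma$. The following consequence of the work of Ein and Lazarsfeld is well known.

\begin{lemma}\label{sesh}
If $\sigma<N$ and $K^2>2N^2$, then $S$ has a fibration of genus $g$ with $2g-2<N$.
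\end{lemma}
\noindent{\bf Proof:}
There is a one-parameter family of irreducible curves $C$ covering $S$, each having a point of multiplicity $m\geq1$, with $KC<Nm$. Such curves satisfy $C^2\geq m(m-1)$ (\cite{EL}; see \cite[5.2.A]{La}). By the Hodge index theorem,
$$m(m-1)K^2\leq C^2K^2<N^2m^2.$$
Hence $m=1$ and $C^2=0$, so the curves $C$ are fibres of a fibration.\Qed

We will also use Miyaoka's generic semipositivity theorem \cite{Mi}: since $\Sigma$ is not uniruled,
\begin{equation}\label{miy}
\Omega_\Sigma|_C\ \text{ is nef for general }C\in|mK|,\ m\gg0.
\end{equation}

Let $X$ be the blow-up of $\Sigma\times\Sigma$ along the diagonal $\Delta$, with exceptional Cartier divisor $E$, and put $\xi:=-E|_E$. Let $K_1,K_2$ be the pull-backs of $K$ by the two projections, and for $t\in\m Q$ set
$$A:=\tfrac12(K_1+K_2),\qquad D_t:=tA-E.$$
Since $5K$ is very ample on $\Sigma$ \cite{Bo}, $D_{10}$ is globally generated and $D_{11}$ is ample.

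The divisor $E$ is a closed subscheme of $\m P(\Omega_\Sigma)$, and they agree over the smooth locus. As $\Sigma$ has isolated hypersurface singularities, $\m P(\Omega_\Sigma)$ is locally a Cartier divisor in $\Sigma\times\m P^2$. So it is Cohen--Macaulay of pure dimension $3$, with no component over a singular point. Therefore it is integral and equal to $E$.

Now embed $\Sigma$ in $\m P^r$, with normal bundle $\mc N$. Then $E$ is the zero scheme of a regular section of $\mc N(1)$ on $\m P(\Omega_{\m P^r}|_\Sigma)$, so its Segre classes are those of the virtual cotangent bundle. By Riemann--Roch for local complete intersections \cite[18.3]{Fu}, the second Chern number of this bundle is $12\chi-K^2=c_2$. Thus $\xi$ and $\xi^2$ push forward to $[\Sigma]$ and $K$, and $\xi^3=K^2-c_2$. This gives
\begin{equation}\label{numbers}
\begin{gathered}
A^4=\tfrac38(K^2)^2,\qquad A^3E=0,\qquad A^2E^2=-K^2,\\
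AE^3=K^2,\qquad E^4=c_2-K^2.
\end{gathered}
\end{equation}

\begin{proposition}\label{big}
Let $0<\eta<1$ be rational. If $\sigma$ is sufficiently large in terms of $\eta$, then $D_\eta$ is big, and the irreducible curves on which it is negative lie in a closed subset $B\subset X$ of dimension $\leq2$.
\end{proposition}
\noindent{\bf Proof:}
It suffices to show that $D_\eta$ is big on $X$ and on every prime divisor of $X$.

Let $W\not\subset E$ be a subvariety of dimension $d$. For $m$ sufficiently divisible and $0\leq j<m$, the divisor $mD_{11}-(m\eta A-jE)$ is globally generated. Subtracting $E$ one step at a time, we get
$$h^0(W,mD_\eta)\geq h^0(W,m\eta A)-m\,h^0(W\cap E,mD_{11}).$$
So $D_\eta|_W$ is big if
\begin{equation}\label{crit}
\eta^dA^dW>d\,D_{11}^{d-1}EW.
\end{equation}
For $W=X$ we have $D_{11}^3E=(\xi+11K)^3\leq397K^2$, because $c_2\geq0$. Thus (\ref{crit}) holds for large $K^2$.

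We may likewise assume that $D_{\eta/2}$ is big. Take a nonzero section of one of its multiples and divide it by the highest possible power of the equation of $E$. This shows that $D_t|_E$ is $\m Q$-effective for some $t<\eta$. Since $D_{11}$ is ample, $D_\eta|_E$ is big.

Now let $W\neq E$ be a prime divisor. Let $\b W$ be its image in $\Sigma\times\Sigma$, which is $\m Q$-Cartier, and let $\mu$ be the multiplicity of $\b W$ along $\Delta$. Let $w_1,w_2$ be the degrees of the fibres of $\b W$ over general points of the two factors, and put $w=w_1+w_2$. Then
$$A^3W=\tfrac38wK^2,$$
$$D_{11}^2EW=23\,\b W\Delta K+\mu(\xi+11K)^2\xi\leq23\,\b W\Delta K+144\mu K^2.$$
If $\b W$ is the pull-back of a curve, then $\mu=0$ and $\b W\Delta K=w$, so (\ref{crit}) holds for large $K^2$.

Otherwise $\b W$ dominates both factors, so $w\geq\sigma$ and $\mu\leq w/\sigma$. Take general curves $C,C'\in|5K|$, of genus $g=15K^2+1$. By Bertini, $G':=\b W\cap(C\times C')$ is reduced. Its components are not rational, so adjunction gives
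$$G'^2\geq-K_{C\times C'}G'\geq-10gw.$$
The class $G:=\b W|_{C\times C}$ has the same self-intersection, and has degrees $5w_1,5w_2$ on the fibres $F_1,F_2$ of $C\times C$. By the Hodge index theorem, the form
$$\langle\alpha,\beta\rangle=(\alpha F_1)(\beta F_2)+(\alpha F_2)(\beta F_1)-\alpha\beta$$
is positive semidefinite. We have
$$\langle G,G\rangle\leq13w^2+10gw,\qquad\langle\Delta_C,\Delta_C\rangle=2g,\qquad\langle G,\Delta_C\rangle=5w-5\,\b W\Delta K.$$
The Cauchy--Schwarz inequality gives
$$\b W\Delta K\leq w+\tfrac15\sqrt{26gw^2+20g^2w}.$$
Hence $D_{11}^2EW$ is at most an absolute constant times $wK^2/\sqrt\sigma$, and (\ref{crit}) holds for large $\sigma$, uniformly in $W$.\Qed

\section{Correspondences}\label{Corr}

A {\em correspondence} is a surface in $\Sigma\times\Sigma$ which dominates both factors. If it is not $\Delta$, we use the same letter for its strict transform in $X$.

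Let $\b F$ be an algebraic closure of $F:=\m C(S)$. By a {\em generic point} we mean a $\m C$-embedding $F\to\b F$, and we denote the inclusion by $x$. The group ${\rm Aut}(\b F/\m C)$ acts transitively on generic points. Finitely many generic points can be seen as dominant morphisms $z:T\to\Sigma$ from one normal projective surface $T$. We write $[y,z]$ for the correspondence which is the image of $(y,z)$; it does not change if an automorphism of $\b F$ is applied to both points. For a correspondence $\Gamma$, let $\Gamma(y)$ be the set of all $z$ with $[y,z]=\Gamma$. Its cardinality is the degree of $\Gamma$ over the first factor.

Put $K_z:=z^*K$. For $z\neq x$, let $E_z$ be the divisorial part of the scheme $(x,z)^{-1}(\Delta)$. The numbers
$$\lambda(z):=\frac{K_xK_z}{K_x^2},\qquad e(z):=\frac{K_xE_z}{K_x^2}$$
depend only on $[x,z]$.

Fix a rational number $\eta>0$. Let $n$ be large and divisible, and put $V:=H^0(\Sigma,\eta nK)$. Given $M$ distinct generic points,
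\begin{equation}\label{jets}
\sigma>M/\eta\ \Longrightarrow\ V\text{ separates simultaneously their jets of order}<n.
\end{equation}
Indeed, blow up their values at a very general point of $T$, with exceptional curves $L_1,\ldots,L_M$. Each $K-\sigma L_j$ is nef, hence so is the average. Thus $\eta K-\sum L_j$ is ample, and (\ref{jets}) follows from Serre vanishing.

Let $U\subset\Sigma$ be a smooth open set with finite complement, which we shrink freely. For a coherent sheaf $\mc G$ on $U$ put $\deg\mc G:=c_1(\mc G)K/K^2$. On $x^{-1}(U)$ we use $K_x$ in place of $K$, so that pull-back preserves degrees. Quotients of $V\otimes\mc O_U$ have degree $\geq0$.

We regard a local section of $V\otimes\mc O_U$ as a section $s(p,q)$ of $\eta nK_2$ on an open set $U'\times\Sigma$. Its order of vanishing along a correspondence can be computed in either variable, because both projections of a correspondence are generically \'etale. Let $\mc R_0$ be the subsheaf of sections of order $\geq n$ along $\Delta$. If $\sigma>1/\eta$, the quotient by $\mc R_0$ is a subsheaf of full rank of the bundle of $(n-1)$-jets of $\eta nK$. Hence, as in the Pl\"ucker formulas,
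\begin{equation}\label{plucker}
\deg\big(V\otimes\mc O_U/\mc R_0\big)\leq\frac{n^3}{6}(1+3\eta)+O(n^2).
\end{equation}

The next lemma measures the effect of imposing a further correspondence.

\begin{lemma}\label{mainlemma}
Let $y\neq x$ and $z$ be generic points, and let $d(z)$ be the number of conjugates of $z$ over $F$. Let $\mc R\subset V\otimes\mc O_U$ be a coherent subsheaf whose sections have order $\geq n$ along $[y,z]$. Denote by $\mc R^j\subset\mc R$ the subsheaf of sections of order $\geq j$ along $[x,z]$, and put $\mc G_j:=\mc R^j/\mc R^{j+1}$ for $0\leq j<n$. Then:
\begin{description}
\item[a)] $\deg\mc G_j\leq\big(j-(n-j)e(y)+\eta n\lambda(z)\big)\rk\mc G_j$;
\item[b)] if $\rk\mc G_j=d(z)(j+1)$ for all $j<n$, then
$$\deg(\mc R/\mc R^n)\leq d(z)\,\frac{n^3}{6}\big(1-2e(y)+3\eta\lambda(z)\big)+O(n^2).$$
\end{description}
\end{lemma}
\noindent{\bf Proof:}
We may take $T_U:=x^{-1}(U)$ smooth, finite and Galois over $U$. For a section $s$ of $\mc R^j$ and $t\in T_U$, take the term of degree $j$ of $s(\,\cdot\,,z(t))$ at the point $x(t)$. This defines a homomorphism
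$$\phi_z:x^*\mc G_j\longrightarrow x^*{\rm Sym}^j\Omega_U\otimes\mc O(\eta nK_z).$$
The direct sum of these maps over the conjugates of $z$ is generically injective.

Consider a general point of a component $\{\tau=0\}$ of $E_y$, of multiplicity $a$. In local coordinates on $U$, the vector $y(t)-x(t)$ is $\tau^a$ times a nowhere vanishing vector. After an affine change of coordinates depending holomorphically on $t$, we have coordinates $(u,v)$ in which $x(t)=(0,0)$ and $y(t)=(0,\tau^a)$. Write
$$s(\,\cdot\,,z(t))=\sum_l u^lf_l(v,t).$$
This function has multiplicity $\geq j$ at $x(t)$ and $\geq n$ at $y(t)$. So for $l\leq j$ the function $f_l$ is divisible by $v^{j-l}(v-\tau^a)^{n-l}$. Therefore the coefficient of $u^lv^{j-l}$ in $\phi_z(s)$ is divisible by $\tau^{a(n-l)}$. The same holds for the conjugates of the pair $(y,z)$.

In particular $\phi_z$ vanishes along $(n-j)E_y$. By (\ref{miy}), the subsheaves of $x^*{\rm Sym}^j\Omega_U$ have slope $\leq j$. This proves a).

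Under the hypothesis of b), $x^*\mc G_j$ has full rank in the direct sum of the images. Each image has degree at most
$$\binom{j+1}{2}+(j+1)\eta n\lambda(z)-e(y)\sum_{l=0}^j(n-l).$$
Summing over $j<n$ gives b).\Qed

\begin{proposition}\label{invol}
Let $0<\eps\leq1$, and let $\sigma$ be sufficiently large in terms of $\eps$. If a correspondence $\Gamma\neq\Delta$ satisfies
$$AE\Gamma>\left(\tfrac12+\eps\right)A^2\Gamma,$$
then it is the graph of an involution.
\end{proposition}
\noindent{\bf Proof:}
Put $\ell:=\lceil1/\eps\rceil+1$ and $M:=128^{\ell+1}$. Choose a rational $\eta>0$ with
\begin{equation}\label{eta}
3\eta M\cdot512^\ell\leq\eps,
\end{equation}
and assume $\sigma>M/\eta$.

Exchanging the factors if necessary, suppose $K_1^2\Gamma\leq K_2^2\Gamma$. Let $d$ be the cardinality of $\Gamma(x)$, and let $e,\lambda$ be the values of $e(y),\lambda(y)$ for $y\in\Gamma(x)$. The Hodge index theorem gives $\lambda\geq1$. Also $AE\Gamma=e\,K_1^2\Gamma$ and $A^2\Gamma\geq\frac12(1+\lambda)K_1^2\Gamma$. Hence
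$$e>\tfrac12+\eps,\qquad\lambda<4e.$$

{\em Step 1: $d<128$ and $\lambda<256$.}
Apply Lemma \ref{mainlemma}, a) to $\mc R=\mc R_0$ and $z=y\in\Gamma(x)$; here $[y,z]=\Delta$. Since $\eta\leq1/32$, for $j<n/4$ we get
$$\deg\mc G_j\leq ne\left(\tfrac12-\tfrac34+\tfrac18\right)\rk\mc G_j=-\frac{ne}{8}\rk\mc G_j.$$
Let $d':=\min\{d,128\}$. By (\ref{jets}), the ranks of these sheaves add up to at least $d'n^2/32$. As $V\otimes\mc O_U/\mc R^{n/4}$ has degree $\geq0$, we obtain from (\ref{plucker}), for $n\to\infty$,
$$\frac{d'e}{256}\leq\frac{1+3\eta}{6}<\frac14.$$
Thus $d'<128$ and $e<64$, as required.

{\em Step 2: the orbit of $x$ under $\Gamma$ is finite.}
Let
$$O_j:=\{x\}\cup\Gamma(x)\cup\cdots\cup\Gamma^j(x),\qquad O:=O_\ell,$$
where $\Gamma^j$ is the $j$-th iterate. Then $|O|\leq M$. By the Hodge index theorem, nef classes on a surface satisfy $(\alpha\gamma)\beta^2\leq2(\alpha\beta)(\beta\gamma)$. Hence $\lambda(z)\leq(2\lambda)^j$ for $z\in\Gamma^j(x)$, and (\ref{eta}) gives
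\begin{equation}\label{small}
3\eta\sum_{z\in O}\lambda(z)\leq\eps.
\end{equation}

Suppose $z\in O_j\setminus O_{j-1}$, with $j\geq1$. Then $z\in\Gamma^{j-1}(y)$ for some $y\in\Gamma(x)$. Applying an automorphism of $\b F$ which sends $y$ to $x$, we see that $[y,z]=[x,z']$ for some $z'\in O_{j-1}$.

Starting from $\mc R_0$, impose order $\geq n$ along the correspondences $[x,z]$, $z\in O$, one at a time and by increasing $j$. By the previous paragraph and (\ref{jets}), Lemma \ref{mainlemma}, b) applies at each step. The final quotient of $V\otimes\mc O_U$ has degree $\geq0$, so
$$0\leq1+(1-2e)(|O|-1)+3\eta\sum_{z\in O}\lambda(z)\leq2-2\eps(|O|-1).$$
Thus $|O|\leq\ell$. It follows that $O_j=O_{j+1}$ for some $j<\ell$, and so $O$ is the whole forward orbit of $x$.

{\em Step 3: $\sum_{z\in O\setminus\{x\}}e(z)\leq1+\eps$.}
If $g\in{\rm Aut}(\b F/\m C)$ and $gx\in O$, then $gO$ is the forward orbit of $gx$. It is contained in $O$, hence equal to it. So the stabilizer of the set $O$ is transitive on $O$ and contains ${\rm Gal}(\b F/F)$. It acts on the compositum of the fields $z(F)$, $z\in O$, through a finite group $G$.

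Now take for $T$ the normalization of the closure of the point $(z)_{z\in O}$ in $\Sigma^O$, and put $Q:=T/G$. The quotient map factors as $\pi\circ x$, where $\pi:\Sigma\dashrightarrow Q$ has degree $|O|$, and $\pi\circ z=\pi\circ x$ for all $z\in O$. Shrinking $U$, we may assume that $x$ is finite over $U$ and that $\pi|_U$ is a quasi-finite morphism to the smooth locus of $Q$. Let $R=K-\pi^*K_Q$ be its ramification divisor.

At a general point of a curve of $U$, the map $\pi$ has the form $(u,v)\mapsto(u,v^a)$. If $z\in O\setminus\{x\}$ agrees with $x$ along a curve of $T$ over this one, then locally $z$ is $x$ followed by $(u,v)\mapsto(u,\zeta v)$, with $\zeta^a=1\neq\zeta$. There are at most $a-1$ such $z$, and for each of them $E_z$ is locally $x^*\{v=0\}$. Hence $\sum E_z\leq x^*R$ over $U$, and
\begin{equation}\label{ram}
\sum_{z\in O\setminus\{x\}}e(z)\leq1-\deg\pi^*K_Q.
\end{equation}

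Let $H$ be the ample $\m Q$-divisor on $Q$ whose pull-back to $T$ is $\sum_{z\in O}K_z$. Then $\deg\pi^*H=\sum\lambda(z)$, and $\pi_*C\equiv mH$ for general $C\in|mK|$. If $p$ is very general and $\Theta$ is a curve through $\pi(p)$, then
$$H\Theta=K\cdot\pi^*\Theta\geq\sigma\mult_p\pi^*\Theta=\sigma\mult_{\pi(p)}\Theta.$$
So, as in (\ref{jets}), the bundle of $(n-1)$-jets of $\eta nH$ is generically generated by global sections. Taking its determinant and letting $n\to\infty$, we get $\deg\pi^*(K_Q+3\eta H)\geq0$. The claim follows from (\ref{small}) and (\ref{ram}).

{\em Step 4: conclusion.}
Since $2e>1+\eps$, at most one $z\in O\setminus\{x\}$ has $e(z)=e$. Hence $d=1$, and $\Gamma$ is the graph of a dominant rational map $i$. Its iterates form the finite set $O$, so $i$ is birational of finite order, and thus an automorphism of $S$ and of $\Sigma$. Finally $i^{-1}\in O$ and $e(i^{-1})=e(i)$, so $i^{-1}=i$.\Qed

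\begin{proposition}\label{surfaces}
Let $0<\eps\leq1$, and let $\sigma$ be sufficiently large in terms of $\eps$. Then every surface $Z\subset X$ satisfies
$$AEZ\leq\big(\rho(S)+\eps\big)A^2Z.$$
\end{proposition}
\noindent{\bf Proof:}
Notice that $AEZ=K_1EZ=K_2EZ$. Up to exchanging the factors, there are four cases.
\begin{description}
\item[a)] $Z\subset E$. A multiple of $AZ$ is an effective cycle on $\m P(\Omega_\Sigma|_C)$, with $C$ as in (\ref{miy}). There $\xi$ is nef, so $AEZ\leq0$.

\item[b)] $Z$ is the strict transform of $\Sigma\times\{q\}$ or of a product of curves $C\times C'$. Then $AEZ=0$, except when $C=C'$. In that case $AEZ=KC$ and $A^2Z=\frac12(KC)^2$, so $AEZ\leq\frac{2}{k(S)}A^2Z$.

\item[c)] $Z$ dominates the first factor and maps onto a curve $C$ of the second. Let $Z_q\subset\Sigma$ be the image of the fibre over a very general $q\in C$. Then
$$AEZ=KC\cdot\mult_qZ_q,\qquad A^2Z\geq\tfrac12\,KC\cdot KZ_q.$$
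Each component $G$ of $Z_q$ moves in a covering family, so $KG\geq\sigma$. If $\mu=\mult_qG$, adjunction on $S$ and the Hodge index theorem give
$$\mu(\mu-1)\leq\frac{(KG)^2}{K^2}+KG+2.$$
For large $\sigma$ this implies $\mu\leq KG/4$. Hence $AEZ\leq\frac12A^2Z$.

\item[d)] $Z$ is a correspondence other than $\Delta$. If it is the graph of an involution $i$, then $AEZ=KR_i$ and $A^2Z=K^2$. Otherwise apply Proposition \ref{invol}.\Qed
\end{description}

\section{Bound of Euler number}\label{BE}

We now pass from surfaces in $X$ to the number $E^4$. Estimating asymptotic cohomology by restriction to ample divisors is a standard technique (cf. \cite{dFKL}). We use Fujita's vanishing theorem \cite[1.4.35]{La}: if $H$ is ample on a projective scheme, there is $j_0$ such that $jH+P$ has no higher cohomology for all $j\geq j_0$ and all nef Cartier divisors $P$.

\begin{proposition}\label{mainprop}
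Let $0<\eta<r$ be rational. Suppose that $D_\eta$ satisfies the conclusion of Proposition \ref{big} and that $D_rAZ\geq0$ for every surface $Z\subset X$. Then
$$c_2-K^2\leq\big((r-\eta)(1+3\eta)+4\eta+6\eta^2\big)K^2.$$
\end{proposition}
\noindent{\bf Proof:}
By continuity we may increase $r$ slightly, and so assume that the hypothesis also holds for some $r'$ with $\eta<r'<r$. Choose an integer $q>0$ such that $L:=qD_\eta$ and $H:=qD_r$ are Cartier and $H-L=q(r-\eta)A$ comes from a very ample divisor on $\Sigma\times\Sigma$. Let $Y\in|H-L|$ be the pull-back of a general hyperplane section. It is an integral threefold.

The curves contracted in $\Sigma\times\Sigma$ are positive for every $D_t$. So an irreducible curve of $Y$ on which $L$ is negative is a component of $Y\cap Z$, where $Z$ is a component of $B$ whose image in $\Sigma\times\Sigma$ is a surface. There are finitely many such curves. By Bertini, $Y\cap Z$ is irreducible, so $D_{r'}$ is nonnegative on it. Thus $D_{r'}|_Y$ is nef. As $D_t$ is ample for large $t$, it follows that $H|_Y$ is ample.

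Fix $b\gg0$ and a general surface $Y'\in|bH|_Y|$. It contains none of the $L$-negative curves, so $L|_{Y'}$ is nef. By Fujita's theorem there is $j_0$ such that $H^1(Y',aL+jH)=0$ for all $a\geq0$ and $j\geq j_0$. For these values, the map
$$H^l(Y,aL+(j-b)H)\longrightarrow H^l(Y,aL+jH)$$
is surjective for $l=1$ and injective for $l=2$. The injectivity and Serre vanishing give $H^2(Y,aL+jH)=0$ for $j\geq j_0$. The surjectivity then gives, for $j\geq j_0$ and a suitable $j'$ with $j_0\leq j'<j_0+b$,
\begin{align*}
h^1(Y,aL+jH)&\leq h^1(Y,aL+j'H)\\
&\leq h^0(Y,aq\eta A+j'H)-\chi(Y,aL+j'H).
\end{align*}
By (\ref{numbers}), $(\eta^3A^3-D_\eta^3)A=(1+3\eta)K^2$. So Riemann--Roch yields
\begin{equation}\label{h1}
h^1(Y,aL+jH)\leq\frac{a^3q^4}{6}(r-\eta)(1+3\eta)K^2+O(a^2+1),
\end{equation}
uniformly in $j\geq j_0$.

We return to $X$. For $m\gg0$, Fujita's theorem gives $H^1(Y,mH+jY)=0$ for all $j\geq0$. Hence $H^2(X,mH)$ injects into $H^2(X,m(H+j_1Y))$ for any $j_1\geq0$. Choosing $j_1$ with $H+j_1Y$ ample, we get $H^2(X,mH)=0$ for $m\gg0$. Going from $mL$ to $mH$ by adding $Y$ one step at a time, we obtain from (\ref{h1})
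\begin{align*}
h^2(X,mL)&\leq\sum_{j=1}^mh^1\big(Y,(m-j)L+jH\big)\\
&\leq\frac{m^4q^4}{24}(r-\eta)(1+3\eta)K^2+O(m^3);
\end{align*}
the terms with $j<j_0$ contribute $O(m^3)$.

Since $L$ is big, duality gives $h^4(X,mL)=0$ for $m\gg0$. Therefore
$$\chi(X,mL)\leq h^0(X,mq\eta A)+h^2(X,mL),$$
and comparing the coefficients of $m^4$,
$$D_\eta^4\leq\eta^4A^4+(r-\eta)(1+3\eta)K^2.$$
On the other hand, by (\ref{numbers}), $D_\eta^4=\eta^4A^4+c_2-K^2-(4\eta+6\eta^2)K^2$.\Qed

\section{Proof of main results}\label{PT}

\noindent{\bf Proof of Proposition \ref{thm2}:}\newline
We may assume that $\eps\leq1$ is rational. Put $\eta:=\eps/100$, and choose a rational $r$ with
$$\rho(S)+\eps/4\leq r\leq\rho(S)+\eps/2.$$
Let $\sigma$ be large in terms of $\eps$. Then Proposition \ref{big} holds for $\eta$, and Proposition \ref{surfaces} gives $D_rAZ\geq0$ for all surfaces $Z$. If $r>11$ we replace it by $11$, which is allowed because $D_{11}$ is ample. By Proposition \ref{mainprop},
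$$c_2-K^2\leq(r+43\eta)K^2\leq\big(\rho(S)+\eps\big)K^2.$$\Qed

\noindent{\bf Proof of Theorem \ref{thm1}:}\newline
Suppose that $\chi>N$ and that $S$ has no fibration of genus $\leq N$. By Noether's inequality $K^2\geq2\chi-6$ and Lemma \ref{sesh}, we can make $\sigma$ as large as we want by choosing $N$ large. So Proposition \ref{thm2} gives $c_2\leq(1+\rho(S)+\eps/2)K^2$.

If $k(S)\geq4$ and $K^2\leq(24/5-\eps)\chi$, then
$$c_2=12\chi-K^2>\left(\tfrac32+\tfrac\eps2\right)K^2.$$
Hence $\rho(S)>\frac12\geq2/k(S)$, and so $\rho(S)=KR_i/K^2$ for some involution $i$. If $k(S)=3$ and $K^2\leq(9/2-\eps)\chi$, then $c_2>(\frac53+\frac\eps2)K^2$. Hence $\rho(S)>\frac23=2/k(S)$, and we conclude in the same way.\Qed

\noindent{\bf Proof of Theorem \ref{thm3}:}\newline
As above, we may assume that $\sigma$ and $K^2$ are large in terms of $c$. Since $c_2\geq2K^2-3c$, Proposition \ref{thm2} gives $\rho(S)\geq\frac34$. As $k(S)\geq3$, there is an involution $i$ with
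$$\theta:=K(K-R_i)\leq K^2/4.$$
Let $\widetilde S$ be the blow-up of $S$ at the $t$ isolated fixed points of $i$, and let $\pi:\widetilde S\to W$ be the quotient map. Then $W$ is smooth and $\theta=K\cdot\pi^*K_W$, where $K$ is pulled back to $\widetilde S$. The holomorphic Lefschetz formula reads $4\chi=8\chi(\mc O_W)+KR_i-t$. Hence
\begin{equation}\label{theta}
\theta\leq8\chi(\mc O_W)+c.
\end{equation}
Suppose that $W$ is not ruled. Let $W_0$ be its minimal model and $P$ the pull-back of $K_{W_0}$ to $\widetilde S$. Then $0\leq KP\leq\theta$.
\begin{description}
\item[a)] Suppose $W_0$ is of general type. The Hodge index theorem gives
$$2K_{W_0}^2K^2\leq\theta^2\leq\theta K^2/4.$$
By Noether's inequality, $8\chi(\mc O_W)\leq4K_{W_0}^2+24\leq\theta/2+24$. Then (\ref{theta}) gives $\theta\leq48+2c$. Since $2K^2\leq\theta^2$, this is impossible for large $K^2$.

\item[b)] Suppose $W_0$ is properly elliptic. By the canonical bundle formula, $K_{W_0}$ is numerically $a$ times a fibre, with $a\geq1/42$ and $a\geq\chi(\mc O_W)-2$. Thus $a\sigma\leq\theta\leq8a+16+c$, which is impossible for large $\sigma$.

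\item[c)] Suppose $W_0$ has Kodaira dimension $0$. Then $\chi(\mc O_W)\leq2$, and (\ref{theta}) gives $c\geq-16$.
\end{description}
So $W$ has Kodaira dimension $\leq0$, and it is ruled if $c<-16$.\Qed

\end{document}
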